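\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\br}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\UT}{T_1\!}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Berger--Croke conjecture on the volume of geodesic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a geodesic ball whose radius is at most half the injectivity radius has at least the volume of the round hemisphere of the same radius. This holds in every dimension, with no assumption on curvature, as conjectured by Berger and Croke. We also show that a complete simply connected manifold without conjugate points has at least Euclidean volume growth, with equality only if it is flat. Both results come from a monotonicity formula, which we obtain by decomposing the unit tangent bundle according to how closely geodesics approach the center of the ball.
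\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected smooth Riemannian manifold of dimension $n\geq 2$. Its \emph{injectivity radius}, written $\inj(M)$, is the supremum of the numbers $L$ such that all geodesic segments of length at most $L$ are minimizing. We write $B(o,r)$ and $S(o,r)$ for the open metric ball and the metric sphere with center $o$ and radius $r$. Let $\al_k$ be the volume of the unit sphere $\bS^k$ and $\beta_n$ the volume of the unit ball in $\br^n$. Berger \cite{Be76,Be77} discovered, in low dimensions, that small balls obey volume bounds in which curvature plays no part. In all dimensions, Croke \cite{Cr80} proved that
\begin{equation}\label{eq:croke}
\Vol(B(o,r)) \geq \frac{\al_n}{2}\left(\frac{2\,\al_{n-1}\, r}{n\,\al_n}\right)^{n} \qquad\text{for } r\leq \inj(M)/2.
\end{equation}
Berger and Croke conjectured that the best constant is that of the round hemisphere. See the survey \cite{CK} for this conjecture and its companions, which concern metric spheres and balls of radius up to $\inj(M)$.

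For surfaces, the conjectured bound is $\frac{8}{\pi}r^2$. Croke \cite{Cr09} obtained $\frac{8-\pi}{2}r^2$, and Chambers, Croke, Liokumovich and Wen \cite{CCLW} reached $\frac{8}{\pi}r^2$ under an additional convexity assumption. Cossarini and Sabourau \cite{CS} found that the sharp bound for the Holmes--Thompson area of a Finsler disk with minimizing geodesics is only $\frac{6}{\pi}r^2$. In higher dimensions, Croke treated metrics of a special form in polar coordinates \cite{Cr83} and proved a sharp bound for the average of $\Vol(B(o,r))$ over the points of a closed manifold \cite{Cr84}.

Our first result establishes the conjecture and its companions at every point and in every dimension.

\begin{thm}\label{thm:main}
Let $M$ be a complete connected Riemannian $n$-manifold with $n\geq 2$, let $o\in M$, and let $0<r<\infty$.
\begin{itemize}
\item[(a)] If $r\leq \inj(M)/2$, then $\displaystyle \Vol(B(o,r))\geq \frac{\al_n}{2}\left(\frac{2r}{\pi}\right)^n$.
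\item[(b)] If $r\leq \inj(M)/2$, then $\displaystyle \Area(S(o,r))\geq \al_{n-1}\left(\frac{2r}{\pi}\right)^{n-1}$.
\item[(c)] If $r\leq \inj(M)$, then $\displaystyle \Vol(B(o,r))\geq \al_n\left(\frac{r}{\pi}\right)^n$.
\end{itemize}
Equality holds in {\rm(a)} or {\rm(b)} if and only if $B(o,r)$ is an open round hemisphere of curvature $(\pi/2r)^2$. Equality holds in {\rm(c)} if and only if $M$ is a round sphere of diameter $r$.
\end{thm}

Part (c) contains Berger's isoembolic inequality $\Vol(M)\geq \al_n(\inj(M)/\pi)^n$ \cite{Be80}. Unlike the original proof, ours does not use the Berger--Kazdan inequality.

The injectivity radius is infinite exactly when $M$ is simply connected and has no conjugate points. In this case one expects large balls to be asymptotically at least as big as Euclidean ones. Croke \cite{Cr92} proved this for universal covers of closed manifolds, and Bangert and Emmerich \cite{BE} proved it for all surfaces. To our knowledge, the case of dimension $n\geq 3$ without a group action has remained open. It is our second result.

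\begin{thm}\label{thm:growth}
Let $M$ be a complete simply connected Riemannian $n$-manifold without conjugate points, with $n\geq 2$, and let $o\in M$. Then
\[
\lim_{r\to\infty}\frac{\Vol(B(o,r))}{\beta_n\, r^n}
\]
exists and lies in $[1,\infty]$. It equals $1$ if and only if $M$ is isometric to $\br^n$.
\end{thm}

Our strategy is taken from the orthospectrum identities of Bridgeman--Kahn \cite{BK} and Vlamis--Yarmola \cite{VY}. There, the unit tangent bundle of a hyperbolic manifold with boundary is divided into pieces according to the maximal geodesic arc through each vector, and each piece is measured by integrating out the length of the arc. The pieces are labeled by homotopy classes of arcs. A ball has only one such class, so we label an arc by its distance to the center instead. The pieces can no longer be computed exactly, but they can be bounded on both sides. The upper bound comes from Santal\'o's formula, as in Croke's work. The lower bound compares each piece with its counterpart in a rotationally symmetric metric having the same sphere areas. Together the two bounds give a monotone quantity, whose initial value is fixed by the smoothness of the metric at the center. In \S\ref{sec:hemi} we work out the hemisphere, where every step is an equality.

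We record two consequences. The first runs the argument of Croke's pinching theorem \cite{Cr88} with the sharp local bound, and gives a gap that is independent of the dimension.

\begin{Cor}\label{cor:sphere}
If $M$ is closed and $\Vol(M)<\frac32\,\al_n(\inj(M)/\pi)^n$, then $M$ is homeomorphic to $\bS^n$.
\end{Cor}

The second was known for metrics that are Euclidean outside a compact set \cite{GG,Cr91}, and for metrics that approach the Euclidean one, together with some derivatives, at a sufficient polynomial rate \cite{GMT}. For $n=2$ it follows from \cite{BE}.

\begin{Cor}\label{cor:flat}
A smooth metric on $\br^n$ without conjugate points whose coefficients satisfy $g_{ij}(x)\to\delta_{ij}$ as $|x|\to\infty$ is flat.
\end{Cor}

\section{Background on geodesic balls}

We will use the standard relations
\begin{equation}\label{eq:const}
\al_n=\frac{2\pi\,\al_{n-2}}{n-1},\qquad \beta_n=\frac{\al_{n-1}}{n}=2\al_{n-2}\int_0^1u^{n-2}\sqrt{1-u^2}\,du,
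\end{equation}
where $\al_0=2$, and we set $\kappa=2\al_{n-1}\al_{n-2}$.

Fix $o\in M$, let $\rho$ be the distance to $o$, and abbreviate $B_t=B(o,t)$ and $S_t=S(o,t)$. Suppose that $\exp_o$ maps the open ball of radius $r$ diffeomorphically onto $B=B_r$. The \emph{area radius} is the function $f\colon[0,r)\to[0,\infty)$ defined by $f(0)=0$ and
\[
\Area(S_t)=\al_{n-1}f(t)^{n-1}.
\]
It is continuous and bounded on $[0,r)$, smooth and positive on $(0,r)$, and satisfies $f(t)/t\to1$ as $t\to0$. Moreover, $\Vol(B)=\al_{n-1}\int_0^rf(t)^{n-1}dt$.

\subsection{Chords}
For a unit vector $v\in\UT B$, let $\gamma_v$ be the geodesic with initial velocity $v$, and let $I_v$ be the component of $\gamma_v^{-1}(B)$ containing $0$. The restriction of $\gamma_v$ to $I_v$ is the \emph{chord} of $v$, and its length is written $\ell(v)$. The function $\ell$ is positive and lower semicontinuous.

We say that $B$ \emph{has short chords} if $\exp_o$ is a diffeomorphism as above and $\ell\leq 2r$ everywhere. This is the case whenever $r\leq\inj(M)/2$. Indeed, a longer chord would contain a closed segment of length $2r$. That segment would be minimizing, although any two points of $B$ are less than $2r$ apart.

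Assume that $B$ has short chords. Then $\rho$ tends to $r$ at both ends of every chord, so we may define
\[
m(v)=\min_{\tau\in I_v}\rho(\gamma_v(\tau))\in[0,r).
\]
For fixed $t\in(0,r)$, the unit vectors tangent to $S_t$ form a manifold of dimension $2n-3$. Hence the vectors whose geodesics are somewhere tangent to $S_t$ form a null set in the $(2n-1)$-manifold $\UT B$. The same is true of the vectors whose geodesics pass through $o$. In particular, every level set of $m$ is null.

\subsection{Unit tangent bundle}
We give $\UT M$ the Liouville measure $d\Omega$, which is the product of the Riemannian volume and the round measure on the fibers. It is preserved by the geodesic flow $\varphi^\tau$. We write $\Vol(V)$ for the measure of $V\subset \UT M$, so that $\Vol(\UT B)=\al_{n-1}\Vol(B)$.

Let $\Sigma_t$ be the set of all unit vectors based at points of $S_t$. Let $\sigma_t$ be the measure on $\Sigma_t$ given by the product of the area of $S_t$ and the round measure on the fibers, and write $\sigma_t(V)$ for $\sigma_t(V\cap\Sigma_t)$. Since $|\nabla\rho|=1$, every Borel set $V\subset\UT B$ satisfies
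\begin{equation}\label{eq:coarea}
\Vol(V)=\int_0^r\sigma_t(V)\,dt.
\end{equation}

For $v\in\Sigma_t$, let $\theta(v)\in[0,\pi]$ be the angle between $v$ and $\nabla\rho$, and put
\[
P(v)=f(t)\sin\theta(v).
\]
Extended by $0$ over $o$, this is a continuous function on $\UT B$. For a rotationally symmetric metric it is Clairaut's first integral, but in general it varies along geodesics. In each fiber the angle $\theta$ has distribution $\al_{n-2}\sin^{n-2}\theta\,d\theta$. Substituting $p=f(t)\sin\theta$ on both halves of $[0,\pi]$ gives
\begin{equation}\label{eq:angle}
\int_{\Sigma_t}\psi(P)\,|\cos\theta|\,d\sigma_t=\kappa\int_0^{f(t)}\psi(p)\,p^{n-2}\,dp
\end{equation}
for every Borel function $\psi\geq0$. We call $\int_E|\cos\theta|\,d\sigma_t$ the \emph{flux} of a set $E\subset\Sigma_t$. We need Santal\'o's formula \cite{Sa} in the following form.

\begin{Lem}\label{lem:santalo}
Let $B$ have short chords, let $0<t<r$, and let $E\subset\Sigma_t$ be a Borel set. Let $k_E(v)$ be the number of $\tau\in I_v$ with $\varphi^\tau v\in E$. Then
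\[
\int_E|\cos\theta|\,d\sigma_t=\int_{\UT B}\frac{k_E}{\ell}\,d\Omega.
\]
\end{Lem}

\begin{proof}
Consider the smooth map $(w,\tau)\mapsto\varphi^\tau w$, defined for $w\in\Sigma_t$ and $\tau\in I_w$. Its Jacobian with respect to $d\sigma_t\,d\tau$ and $d\Omega$ is $|\cos\theta(w)|$ at $\tau=0$. It is the same for every $\tau$, because the flow preserves $d\Omega$. A vector $v$ has exactly $k_E(v)$ preimages with $w\in E$, and each of them has $\ell(w)=\ell(v)$. Apply the area formula to the function $\mathbf 1_E(w)/\ell(w)$ and integrate out $\tau$.
\end{proof}

\subsection{The delay function}
Let $q(u)=1-\sqrt{1-u^2}$ for $0\leq u\leq1$ and $q(u)=1$ for $u\geq1$. For $p,c>0$, define
\begin{equation}\label{eq:delay}
G(p)=\int_0^rq\!\left(\frac{p}{f(t)}\right)dt,\qquad \Theta(c)=\frac{2n}{\pi c^n}\int_0^cp^{n-2}\,G(p)\,dp.
\end{equation}
The function $G$ is continuous, so $\Theta$ is $C^1$. Both depend only on the areas of the spheres $S_t$. For a rotationally symmetric metric, $2(r-G(p))$ is the delay time of classical ray theory, and the Abel inversion in Lemma \ref{lem:abel} below is the one behind the Herglotz--Wiechert formula. Our monotone quantity will be $\Theta$.

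\section{A round hemisphere}\label{sec:hemi}

The extremal case shows what has to be estimated. Let $B$ be the open hemisphere in $\bS^n$ centered at $o$, so that $r=\pi/2$ and $f(t)=\sin t$. Every chord is half of a great circle and has length exactly $2r$. The function $P$ is constant along chords. Evaluating it at the point closest to $o$ gives $P=\sin m$, and therefore
\begin{equation}\label{eq:hemisets}
\{m<s\}=\{P<\sin s\}.
\end{equation}
The set on the left is a union of chords, so it can be measured by Santal\'o's formula. The set on the right can be measured by \eqref{eq:angle}. In a general ball the two sets differ, and our task is to compare them.

We will also need the function $G$ for this example. Take a chord with $P=p\in(0,1)$, and let $\phi$ be the longitude about $o$ in the great $2$-sphere containing $o$ and the chord. Along the chord we have $\dot\phi\sin^2\rho=p$, so
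\[
\dot\rho^2=1-\frac{p^2}{\sin^2\rho}=1-p\,\dot\phi.
\]
From the midpoint to an endpoint, arc length and longitude both increase by $\pi/2$. Hence
\[
\int_{\arcsin p}^{\pi/2}\sqrt{1-\frac{p^2}{\sin^2t}}\;dt=\int\dot\rho^2\,d\tau=\frac{\pi}{2}(1-p).
\]
It follows that
\begin{equation}\label{eq:hemiG}
G(p)=\frac\pi2\min(p,1),
\end{equation}
and that $\Theta(c)=1$ for $0<c\leq1$.

\section{Inequality for balls with short chords}

Theorem \ref{thm:main} will be deduced from the following statement, which involves nothing outside the ball.

\begin{thm}\label{thm:short}
If $B=B(o,r)$ has short chords, then $\Theta$ is nonincreasing, $\Theta(c)\to1$ as $c\to0$, and
\[
\Vol(B)\geq\frac{\al_n}{2}\left(\frac{2r}{\pi}\right)^n.
\]
Equality holds only if $B$ is an open round hemisphere centered at $o$.
\end{thm}

\begin{Rem}
(1) This bound exceeds \eqref{eq:croke} by the factor $\big(n\al_n/(\pi\al_{n-1})\big)^n$. By Stirling's formula, the $n^{th}$ root of this factor is asymptotic to $\sqrt{2n/\pi}$.

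(2) By \cite{CS}, the theorem has no Finsler analogue with the same constant. The Riemannian structure enters through the distribution of angles \eqref{eq:angle}.
\end{Rem}

We first bound the pieces $\{m<s\}$ from above, then bound them from below, and finally integrate the resulting inequality. Until \S\ref{sec:conseq}, the ball $B$ has short chords.

\subsection{Decomposition of the Unit Tangent Bundle}
For $0\leq s\leq r$, let
\[
V_s=\{v\in\UT B\mid m(v)<s\}
\]
be the set of vectors whose chords enter $B_s$. These open sets increase from $V_0=\emptyset$ to $V_r=\UT B$. We measure the family of chords in $V_s$ by the number $c_s\geq 0$ defined by
\begin{equation}\label{eq:cs}
2\int_{V_s}\frac{d\Omega}{\ell}=\frac{\kappa\, c_s^{\,n-1}}{n-1}.
\end{equation}
Since $\ell\leq2r$, we have at once
\begin{equation}\label{eq:upper}
\Vol(V_s)\leq\frac{\kappa\, r\,c_s^{\,n-1}}{n-1}.
\end{equation}

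\begin{Lem}\label{lem:cs}
If $0<s\leq t<r$, then the flux of $V_s\cap\Sigma_t$ is at least $\kappa c_s^{\,n-1}/(n-1)$, and $0<c_s\leq f(t)$. The function $s\mapsto c_s$ is finite and continuous on $[0,r]$, with $c_0=0$.
\end{Lem}

\begin{proof}
A chord that enters $B_s$ meets $S_t$ at least twice. Thus $k_E\geq2$ on $V_s$ for $E=V_s\cap\Sigma_t$, and Lemma \ref{lem:santalo} gives the bound on the flux. By \eqref{eq:angle}, the flux of all of $\Sigma_t$ is $\kappa f(t)^{n-1}/(n-1)$, so $c_s\leq f(t)$. Also, $c_s>0$ because $V_s$ contains $\UT B_s$.

As $f$ is bounded, letting $s\to r$ shows that $d\Omega/\ell$ is a finite measure on $\UT B$. The level sets of $m$ are null, so the left side of \eqref{eq:cs} is continuous in $s$.
\end{proof}

\subsection{Estimating $\Vol(V_s)$}
Guided by \eqref{eq:hemisets}, we compare $V_s$ with the sets
\[
W_c=\{v\in\UT B\mid P(v)<c\},\qquad c>0.
\]
On $\Sigma_t$ we have $|\cos\theta|=\sqrt{1-P^2/f(t)^2}$. Hence \eqref{eq:coarea} and \eqref{eq:angle} give
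\begin{equation}\label{eq:Wc}
\Vol(W_c)=\kappa\int_0^r\int_0^{\min(c,f(t))}\frac{p^{n-2}}{\sqrt{1-p^2/f(t)^2}}\;dp\,dt.
\end{equation}
Among the subsets of $\Sigma_t$ with a given flux, the smallest consists of the vectors closest to the normal line. This instance of the bathtub principle \cite[Theorem 1.14]{LL} is the content of the next lemma.

\begin{Lem}\label{lem:slice}
For all $s,t\in(0,r)$ we have $\sigma_t(V_s)\geq\sigma_t(W_{c_s})$. If equality holds, then $V_s$ and $W_{c_s}$ agree $\sigma_t$-almost everywhere.
\end{Lem}

\begin{proof}
If $t<s$, then $\Sigma_t\subset V_s$ and both claims are clear. Let $t\geq s$, and put $V=V_s\cap\Sigma_t$ and $W=W_{c_s}\cap\Sigma_t$. Since $c_s\leq f(t)$, we may set $h=\sqrt{1-c_s^2/f(t)^2}$, and then $W=\{|\cos\theta|>h\}$. By \eqref{eq:angle}, the flux of $W$ is $\kappa c_s^{\,n-1}/(n-1)$. By Lemma \ref{lem:cs}, this is at most the flux of $V$. Therefore
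\[
h\big(\sigma_t(V)-\sigma_t(W)\big)\geq\int_{\Sigma_t}(\mathbf 1_V-\mathbf 1_W)\big(h-|\cos\theta|\big)\,d\sigma_t=\int_{V\triangle W}\big|h-|\cos\theta|\big|\,d\sigma_t.
\]
The last integrand is positive almost everywhere. So either $V\triangle W$ is null, or else $h>0$ and $\sigma_t(V)>\sigma_t(W)$.
\end{proof}

Define the \emph{defect}
\[
D(c)=\frac{\kappa\, r\,c^{n-1}}{n-1}-\Vol(W_c).
\]

\begin{Prop}\label{prop:defect}
We have $D(c)\geq0$ for every $c>0$. Moreover, for $0<s<r$,
\begin{equation}\label{eq:defect}
D(c_s)\geq\int_0^r\big(\sigma_t(V_s)-\sigma_t(W_{c_s})\big)\,dt.
\end{equation}
In particular, if $D(c_s)=0$, then $V_s=W_{c_s}$ up to a null set.
\end{Prop}

\begin{proof}
Inequality \eqref{eq:defect} follows from \eqref{eq:upper} and \eqref{eq:coarea}. Lemma \ref{lem:slice} then gives $D(c_s)\geq0$, as well as the last claim. By Lemma \ref{lem:cs}, every $c\in(0,c_r)$ equals $c_s$ for some $s\in(0,r)$. If $c\geq c_r$, then $W_c\subset V_r$, and \eqref{eq:upper} with $s=r$ gives $D(c)\geq0$.
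\end{proof}

\subsection{Integration}
The defect turns out to be a multiple of the derivative of $\Theta$.

\begin{Lem}\label{lem:deriv}
For every $c>0$,
\begin{equation}\label{eq:DG}
D(c)=\kappa\left(n\int_0^cp^{n-2}G(p)\,dp-c^{n-1}G(c)\right).
\end{equation}
Equivalently, $D(c)=-\frac{\pi\kappa}{2n}\,c^{n+1}\,\Theta'(c)$.
\end{Lem}

To find the initial value of $\Theta$, we express $G$ through the distribution function
\[
F(y)=\big|\{t\in(0,r)\mid f(t)\leq y\}\big|,
\]
where $|\cdot|$ denotes Lebesgue measure. For any nondecreasing function $H\geq0$ on $(0,\infty)$, put
\[
\cA H(p)=\int_p^\infty\frac{p^2\,H(y)}{y^2\sqrt{y^2-p^2}}\;dy.
\]
The kernel here is the derivative of $\sqrt{1-p^2/y^2}$ with respect to $y$, so its integral over $y\geq\max(p,f(t))$ is $q(p/f(t))$. Tonelli's theorem gives
\begin{equation}\label{eq:GAF}
G=\cA F.
\end{equation}

\begin{Lem}\label{lem:abel}
Let $H\geq 0$ be nondecreasing on $(0,\infty)$, with $H(y)/y$ bounded.
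\begin{itemize}
\item[(a)] If $H(y)=ay$, then $\cA H(p)=\pi ap/2$. If $H(y)/y$ tends to $a$ at $0$ (or at $\infty$), then $\cA H(p)/p$ tends to $\pi a/2$ at $0$ (or at $\infty$).
\item[(b)] Two such functions whose transforms agree almost everywhere are equal almost everywhere.
\end{itemize}
\end{Lem}

We prove both lemmas at the end of this subsection. Granting them, Proposition \ref{prop:defect} shows that $\Theta$ is nonincreasing. By Lemma \ref{lem:cs}, $f$ has a positive lower bound on each interval $[s,r)$. Since $f(t)/t\to1$ as $t\to0$, it follows that $F(y)/y$ is bounded and tends to $1$ as $y\to0$. Lemma \ref{lem:abel}(a) gives $G(p)/p\to\pi/2$, and hence $\Theta(c)\to1$, as $p,c\to0$. We conclude that $\Theta\leq1$ everywhere.

Now rescale the metric so that $r=\pi/2$. Then
\begin{equation}\label{eq:chain}
\begin{split}
\frac{\pi}{2n}\;\geq\;\frac{\pi}{2n}\,\Theta(1)
&=\frac{\pi}{2(n-1)}-\int_0^{\pi/2}\!\int_0^{\min(1,f(t))}p^{n-2}\sqrt{1-\frac{p^2}{f(t)^2}}\;dp\,dt\\
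&\geq\frac{\pi}{2(n-1)}-\int_0^{\pi/2}f(t)^{n-1}\,dt\;\int_0^1u^{n-2}\sqrt{1-u^2}\,du\\
&=\frac{\pi}{2(n-1)}-\frac{\Vol(B)}{2n\,\al_{n-2}}.
\end{split}
\end{equation}
In the second line we raised the upper limit of the inner integral to $f(t)$, and in the third we used \eqref{eq:const}. Thus $\Vol(B)\geq\pi\al_{n-2}/(n-1)=\al_n/2$. Undoing the rescaling yields the inequality of Theorem \ref{thm:short}:
\[
\boxed{\;\Vol(B)\geq\frac{\al_n}{2}\left(\frac{2r}{\pi}\right)^n\;}
\]

\begin{proof}[Proof of Lemma \ref{lem:deriv}]
The function $q$ is absolutely continuous, and
\[
uq'(u)-q(u)=\begin{cases}(1-u^2)^{-1/2}-1&\text{if }0<u<1,\\ -1&\text{if }u>1.\end{cases}
\]
Fix $t$ and write $z=f(t)$ and $u=p/z$. We have
\[
\frac{d}{dp}\big(p^{n-1}q(u)\big)-n\,p^{n-2}q(u)=p^{n-2}\big(uq'(u)-q(u)\big).
\]
Integrating over $0<p<c$ gives
\[
c^{n-1}q(c/z)-n\int_0^cp^{n-2}q(p/z)\,dp=\int_0^{\min(c,z)}\frac{p^{n-2}}{\sqrt{1-p^2/z^2}}\;dp-\frac{c^{n-1}}{n-1}.
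\]
Integrating over $0<t<r$ and using \eqref{eq:Wc} gives \eqref{eq:DG}. The second formula follows by differentiating \eqref{eq:delay}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:abel}]
The substitution $y=px$ gives
\begin{equation}\label{eq:scale}
\frac{\cA H(p)}{p}=\int_1^\infty\frac{H(px)}{px}\,\frac{dx}{x\sqrt{x^2-1}}.
\end{equation}
The measure $dx/(x\sqrt{x^2-1})$ on $(1,\infty)$ has mass $\pi/2$, so (a) follows by dominated convergence.

For (b), let $0<b<y$. The substitution $w=p^{-2}$ gives
\[
\int_b^y\frac{dp}{p\sqrt{(p^2-b^2)(y^2-p^2)}}=\frac1{2by}\int_{y^{-2}}^{b^{-2}}\frac{dw}{\sqrt{(b^{-2}-w)(w-y^{-2})}}=\frac{\pi}{2by}.
\]
By Tonelli's theorem,
\[
\int_b^\infty\frac{\cA H(p)}{p^3\sqrt{p^2-b^2}}\;dp=\frac{\pi}{2b}\int_b^\infty\frac{H(y)}{y^3}\;dy.
\]
The integral on the right is finite, and its derivative in $b$ recovers $H$ almost everywhere.
\end{proof}

We will use (b) together with the observation that a monotone function on $(0,\infty)$ which agrees almost everywhere with a continuous function agrees with it everywhere.

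\subsection{Equality}
When the defect vanishes, $P$ becomes a first integral, and this forces rotational symmetry.

\begin{Lem}\label{lem:rigid}
Suppose that $V_s=W_{c_s}$ up to a null set for every $s\in(0,r)$. Then $f$ is nondecreasing, and in polar coordinates the metric on $B$ is $dt^2+f(t)^2g_{\bS^{n-1}}$.
\end{Lem}

\begin{proof}
Since $\UT B_s\subset V_s$, we have $P<c_s$ almost everywhere on $\UT B_s$. Hence $f\leq c_s$ on $(0,s)$. As $c_s\leq f(s)$, we see that $f$ is nondecreasing and that $c_s=f(s)$.

Let $c>0$. If $f$ takes the value $c$, let $s$ be the first point where it does so. Then $\{f\circ m<c\}=V_s$, which equals $\{P<c\}$ up to a null set. If $f$ does not take the value $c$, then both sets are all of $\UT B$. Letting $c$ range over the positive rationals, we obtain $P=f\circ m$ almost everywhere. Now $m$ is constant along chords, the flow preserves null sets, and $P$ is continuous. Therefore $P$ is constant along every chord.

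Along a chord, away from $o$, we have $P^2=f(\rho)^2(1-\dot\rho^2)$. Differentiating gives
\[
f(\rho)f'(\rho)\,\dot\rho\,(1-\dot\rho^2)=f(\rho)^2\,\dot\rho\,\ddot\rho.
\]
Thus $\Hess\rho(v,v)=(f'/f)\sin^2\theta(v)$ for all unit vectors with $\cos\theta(v)\neq0$, and by continuity for all unit vectors not based at $o$. If the metric is written as $dt^2+g_t$, this says that $\partial_tg_t=2(f'/f)\,g_t$. So $g_t/f(t)^2$ does not depend on $t$. Its limit as $t\to0$ is $g_{\bS^{n-1}}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:short}]
Suppose that $r=\pi/2$ and $\Vol(B)=\al_n/2$. Both inequalities in \eqref{eq:chain} are then equalities. The second gives $f\leq1$. The first gives $\Theta=1$ on $(0,1]$, so $G(p)=\pi p/2$ and $D=0$ on that interval. Since $c_s\leq f(s)\leq1$, Proposition \ref{prop:defect} shows that Lemma \ref{lem:rigid} applies.

It remains to identify $f$. As $f\leq1$, we have $G(p)=\pi/2$ for $p\geq1$. So $G$ coincides with the function \eqref{eq:hemiG} of the hemisphere. By \eqref{eq:GAF} and Lemma \ref{lem:abel}(b), the functions $f$ and $\sin$ have the same distribution function on $(0,\pi/2)$. Both are continuous and nondecreasing, so $f(t)=\sin t$.
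\end{proof}

\subsection{Spheres and larger balls}\label{sec:conseq}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The stated round models clearly give equality. Part (a) is a special case of Theorem \ref{thm:short}.

For (b), rescale so that $r=\pi/2$. Since $r<\inj(M)$, the area radius is defined and continuous at $r$, and Lemma \ref{lem:cs} gives $c_r\leq f(r)$. By \eqref{eq:upper} with $s=r$ and \eqref{eq:const},
\[
\Vol(B)=\frac{\Vol(V_r)}{\al_{n-1}}\leq\frac{\pi\al_{n-2}}{n-1}\,f(r)^{n-1}=\frac{\al_n}{2}\,f(r)^{n-1}.
\]
Part (a) now gives $f(r)\geq1$, which is (b). If $f(r)=1$, then equality holds in (a).

For (c), rescale so that $r=\pi$, and let $v$ be a unit vector at $o$. The points $\gamma_v(\pm\pi/2)$ are at distance $\pi$ from each other. The open balls of radius $\pi/2$ about them are therefore disjoint, and both lie in $B(o,\pi)$. By (a), each has volume at least $\al_n/2$, which proves the inequality.

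If equality holds, then these balls have constant curvature $1$ for every $v$. They cover $B(o,\pi)\setminus\{o\}$, so $B(o,\pi)$ has constant curvature $1$. Every geodesic from $o$ then has a conjugate point at distance $\pi$, so $M$ is the closure of $B(o,\pi)$. Hence $M$ is a quotient of the unit sphere. Its volume is at least $\al_n$, so it is the sphere itself.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
Rescale so that $\inj(M)=\pi$, and choose a maximal set of points with pairwise distances at least $\pi$. The balls of radius $\pi/2$ about these points are disjoint, so by Theorem \ref{thm:main}(a) there are at most two points. The balls of radius $\pi$ about them are open $n$-cells and cover $M$. A closed $n$-manifold that is the union of two open $n$-cells is homeomorphic to $\bS^n$, by the generalized Schoenflies theorem \cite{Br}.
\end{proof}

\section{Growth for manifolds without conjugate points}

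In this section $M$ is as in Theorem \ref{thm:growth}, so all geodesics are minimizing and all balls have short chords. We let the radius tend to infinity and read off the volume growth from the limit of $\Theta$.

\subsection{Passing to the limit}
Objects attached to the ball $B_r$ now carry a superscript $r$. The functions $f$ and $P$ and the measures $\sigma_t$ do not depend on $r$. We define $F$, $G$, $\Theta$, $m$, $V_s$ and $W_c$ as before, with $r=\infty$ and with complete geodesics in place of chords. We define $D$ by \eqref{eq:DG}.

Theorem \ref{thm:main}(b) gives $f(t)\geq2t/\pi$, so $F(y)\leq\pi y/2$. Hence $G=\cA F$ is finite, and it is continuous by dominated convergence. By monotone convergence, $G^r\to G$, $\Theta^r\to\Theta$ and $D^r\to D$ pointwise. Thus $\Theta$ is nonincreasing and at most $1$. Put
\[
a=\lim_{c\to\infty}\Theta(c)\in[0,1].
\]

\begin{Lem}\label{lem:limit}
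For each $s>0$, the number $c_s=c_s^r$ is the same for all $r\geq2s$. It satisfies $0<c_s\leq f(t)$ for $t\geq s$, and $c_s\to\infty$ as $s\to\infty$. The conclusions of Lemma \ref{lem:slice} hold for all $s,t>0$, and
\begin{equation}\label{eq:defectinf}
D(c_s)\geq\int_0^\infty\big(\sigma_t(V_s)-\sigma_t(W_{c_s})\big)\,dt.
\end{equation}
\end{Lem}

\begin{proof}
Suppose that $z$ lies on the geodesic segment from $x$ to $y$. The segment is minimizing, so $2\rho(z)\leq\rho(x)+\rho(y)+d(x,y)\leq2\rho(x)+2\rho(y)$. Hence a segment from a point of $S_t$ to a point of $B_s$ stays in $B_{s+t}$. In particular,
\begin{equation}\label{eq:stable}
V_s^r\cap\Sigma_t=V_s\cap\Sigma_t\qquad\text{whenever } r\geq s+t.
\end{equation}

Let $E$ be the set of vectors in $\Sigma_s$ that point strictly into $B_s$ and whose geodesics do not meet $B_s$ at any negative time. Geodesics in $M$ are proper. So a geodesic that meets $B_s$ and is nowhere tangent to $S_s$ has exactly one tangent vector in $E$, at its first entrance. If $r\geq2s$, the previous paragraph shows that this entrance and all visits of the geodesic to $B_s$ lie on a single chord of $B_r$. Thus $k_E=\mathbf 1_{V_s^r}$ almost everywhere on $\UT B_r$. By Lemma \ref{lem:santalo}, the left side of \eqref{eq:cs} is twice the flux of $E$, which does not depend on $r$.

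The bounds on $c_s$ come from Lemma \ref{lem:cs}. Taking $r=2s$ in \eqref{eq:upper} gives
\[
\al_{n-1}\Vol(B_s)\leq\frac{2\kappa\, s\,c_s^{\,n-1}}{n-1},
\]
so $c_s\to\infty$ by Theorem \ref{thm:main}(a). Lemma \ref{lem:slice} carries over by \eqref{eq:stable}. Finally, the integrand in \eqref{eq:defect} is nonnegative, so for $r\geq2s$ we have
\[
D^r(c_s)\geq\int_0^{r-s}\big(\sigma_t(V_s)-\sigma_t(W_{c_s})\big)\,dt.
\]
Let $r\to\infty$.
\end{proof}

\begin{Lem}\label{lem:tauber}
We have $F(y)/y\to a$ as $y\to\infty$, and $D(c)=o(c^n)$ as $c\to\infty$.
\end{Lem}

\begin{proof}
Let $R_k\to\infty$ and put $F_k(y)=F(R_ky)/R_k$. These functions are nondecreasing and bounded by $\pi y/2$. By Helly's selection theorem, a subsequence converges pointwise to a nondecreasing function $F_*$ with the same bound. By \eqref{eq:scale} we have $\cA F_k(p)=G(R_kp)/R_k$, so
\[
\frac{2n}{\pi c^n}\int_0^cp^{n-2}\cA F_k(p)\,dp=\Theta(R_kc)\longrightarrow a
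\]
for every $c>0$. Dominated convergence gives $\int_0^cp^{n-2}\cA F_*(p)\,dp=\pi ac^n/(2n)$ for all $c$. Therefore $\cA F_*(p)=\pi ap/2$ almost everywhere, and Lemma \ref{lem:abel} gives $F_*(y)=ay$. In particular, $F(R_k)/R_k\to a$ along the subsequence. As $(R_k)$ was arbitrary, $F(y)/y\to a$.

Lemma \ref{lem:abel}(a) now gives $G(p)/p\to\pi a/2$ as $p\to\infty$. The second claim follows from \eqref{eq:DG}.
\end{proof}

\subsection{Computing the volume growth}

\begin{Prop}\label{prop:ratio}
As $s\to\infty$, the ratio $\Vol(B_s)/(\beta_ns^n)$ tends to $a^{1-n}$, which is interpreted as $\infty$ when $a=0$.
\end{Prop}

\begin{proof}
The set of $t\in(0,s)$ with $f(t)>y$ has measure at least $\max(s-F(y),0)$. Integrating against $(n-1)y^{n-2}dy$ and substituting $y=sx$, we obtain
\[
\frac{\Vol(B_s)}{\beta_ns^n}=\frac{n}{s^n}\int_0^sf(t)^{n-1}dt\geq n(n-1)\int_0^\infty x^{n-2}\max\left(1-\frac{F(sx)}{s},\,0\right)dx.
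\]
By Lemma \ref{lem:tauber} and Fatou's lemma, the lower limit is at least
\[
n(n-1)\int_0^\infty x^{n-2}\max(1-ax,0)\,dx=a^{1-n}.
\]

For the upper limit we may assume that $a>0$. Fix $\lambda>1$, and split $B_s$ according to whether $f\circ\rho$ exceeds $\lambda c_s$. Let $\eta>0$ be the proportion of unit vectors in a fiber that have $\sin\theta\geq1/\lambda$. If $t<s$ and $f(t)>\lambda c_s$, then $V_s$ contains $\Sigma_t$, while $W_{c_s}$ misses at least the proportion $\eta$ of it. So \eqref{eq:defectinf} and Lemma \ref{lem:tauber} give
\[
\eta\,\al_{n-1}\Vol\big(B_s\cap\{f\circ\rho>\lambda c_s\}\big)\leq D(c_s)=o(c_s^{\,n}).
\]
For the rest of the ball, integration by parts and Lemma \ref{lem:tauber} give
\[
\Vol\big(\{f\circ\rho\leq\lambda c_s\}\big)=\al_{n-1}\int_{(0,\lambda c_s]}y^{n-1}\,dF(y)=\big(a+o(1)\big)\,\beta_n\lambda^nc_s^{\,n}.
\]
Finally, $f\geq c_s$ on $[s,\infty)$, so $F(y)\leq s$ for all $y<c_s$. Hence $ac_s\leq(1+o(1))\,s$. Combining the three estimates shows that the upper limit is at most $\lambda^na^{1-n}$. Let $\lambda\to1$.
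\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By Proposition \ref{prop:ratio}, the limit exists and equals $a^{1-n}\geq1$. For $\br^n$ it is $1$. Conversely, suppose that $a=1$. Then $\Theta\equiv1$, so $G(p)=\pi p/2$ and $D\equiv0$. By Lemma \ref{lem:limit}, we have $V_s=W_{c_s}$ up to a null set for every $s$. The proof of Lemma \ref{lem:rigid} uses only this fact and the bound $c_s\leq f(s)$, so it applies with $r=\infty$. Thus $f$ is nondecreasing and the metric is $dt^2+f(t)^2g_{\bS^{n-1}}$. Lemma \ref{lem:abel} gives $F(y)=y$, and hence $f(t)=t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
For every $\varepsilon>0$, the metric is $(1+\varepsilon)$-bi-Lipschitz to the Euclidean one outside a compact set. So it is complete, $d(0,x)/|x|\to1$ as $|x|\to\infty$, and $\Vol(B(0,r))/(\beta_nr^n)\to1$. Apply Theorem \ref{thm:growth}.
\end{proof}

\end{document}
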